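\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Sing}{\operatorname{Sing}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[Fundamental groups and Whitney equisingular families]{Fundamental groups of bases of Whitney equisingular families with canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the base of a Whitney equisingular family of projective varieties with canonical singularities has infinite fundamental group, provided that the family is not birationally isotrivial and that its general fiber has positive geometric genus and a good minimal model. The base need not be compact, and no Torelli theorem is assumed. The proof rests on a symplectic form of Thom's isotopy lemma, valid for arbitrary singularities, which allows us to count pseudoholomorphic sections without a simultaneous resolution.
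\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are irreducible and defined over $\C$. Cohomology is sheaf cohomology, with complex coefficients unless otherwise indicated.

This paper studies the topology of the base of an equisingular family. For smooth families of maximal variation, Viehweg's hyperbolicity conjecture asserts that the base is of log general type. It was proved by Viehweg--Zuo \cite{VZ}, Campana--P\u aun \cite{CP} and Popa--Schnell \cite{PS}. Park extended it to singular fibers under the following condition.

\begin{defn}[{\cite[Definition 1.2]{Pa}}]
A morphism $f:U\to V$ to a smooth variety is \emph{Whitney equisingular} if $U$ has a Whitney stratification all of whose strata are smooth over $V$.
\end{defn}

\begin{thm}[{\cite[Theorem 1.3]{Pa}}]\label{thm:park}
Suppose that a smooth quasi-projective variety $V$ carries a flat Whitney equisingular projective family of maximal variation, with Gorenstein rational fibers, whose general fiber has a good minimal model. Then $V$ is of log general type.
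\end{thm}

For families of curves, the base is also constrained topologically: its universal cover maps to Teichm\"uller space, a bounded domain. L\"u, Sun and Zuo proposed that this persists in higher dimension. Their \emph{topological hyperbolicity} conjecture predicts exponential growth for the fundamental group of the base of a smooth polarized family with semi-ample canonical bundle and quasi-finite moduli map; see \cite{LSZ} and \cite[Conjecture 8.1.3]{Zu}. The evidence given there comes from Torelli theorems and from elliptic surfaces without multiple fibers.

Even the infiniteness of $\pi_1(V)$ does not follow from the proofs of Viehweg hyperbolicity. They produce symmetric differentials on $V$, and there are simply connected varieties with ample cotangent bundle. Nor does it follow from period maps, which can have positive dimensional fibers when the canonical bundle is very ample \cite{BC}.

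Our main result establishes infiniteness for families of positive geometric genus, with the singularities allowed in Theorem \ref{thm:park} and their non-Gorenstein analogues. We call a family \emph{birationally isotrivial} if two very general fibers are birational.

\begin{thm}\label{thm:main}
Let $f:U\to V$ be a flat projective Whitney equisingular morphism to a smooth quasi-projective variety, whose fibers are varieties with canonical singularities. Assume that the general fiber has $p_g>0$ and has a good minimal model. If $f$ is not birationally isotrivial, then $\pi_1(V)$ is infinite.
\end{thm}

There is no restriction on the dimension of the singular loci or on the degenerations at infinity. For fibers of general type, good minimal models exist by \cite{BCHM}. For isolated hypersurface singularities, equisingularity can be tested with Teissier's Milnor sequence $\mu^{(*)}$, and we obtain the following.

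\begin{cor}\label{cor:hyp}
Let $V$ be a smooth quasi-projective variety with finite fundamental group. Let $f:U\to V$ be a flat projective family of varieties of general type with $p_g>0$ and isolated rational hypersurface singularities. If the multiset of Milnor sequences is the same for all fibers, then $f$ is birationally isotrivial.
\end{cor}

Theorem \ref{thm:main} falls short of topological hyperbolicity in two respects. It says nothing about the growth of $\pi_1(V)$, and its proof uses $p_g>0$ in an essential way.

\subsubsection*{\textnormal{\textbf{Interpretation via moduli theory.}}}
Park introduced the locally closed substacks $\M_{n,v}^{\{\mu_s^{(*)}\}}$ of the moduli stack of stable varieties. They parametrize canonically polarized varieties with isolated rational hypersurface singularities and prescribed Milnor sequences. By Theorem \ref{thm:park}, a smooth variety mapping generically finitely to such a stratum is of log general type. By Corollary \ref{cor:hyp}, if it has positive dimension and maps to the locus $p_g>0$, then it also has infinite fundamental group.

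\subsubsection*{\textnormal{\textbf{What is new.}}}
We restrict the family to two-spheres in a compactification of $V$ and study its pseudoholomorphic sections. For Hamiltonian fibrations with closed smooth fibers this technique is due to Seidel \cite{Se}, Lalonde--McDuff--Polterovich \cite{LMP} and McDuff \cite{Mc00}. In particular, McDuff observed that a non-uniruled fiber forces a nonzero count of sections through a point \cite{Mc09}. Our fibers are singular, and we have no simultaneous resolution. The first new ingredient replaces it.

\begin{thm}[Symplectic isotopy lemma]\label{thm:isotopy}
Let $U\subset\P^m\times V$ be a closed subvariety that is Whitney equisingular over $V$, with strata $U_\alpha$. Let $B\subset V$ be a ball with center $v$. There is a homeomorphism of $\P^m\times B$ over $B$ that maps each $(U_\alpha)_v\times B$ diffeomorphically onto $U_\alpha|_B$, preserving the Fubini--Study forms on the fibers of the strata.
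\end{thm}

For a family of smooth submanifolds this is well known; see \cite{ACL}. Our proof is a Hamiltonian version of Verdier's construction of rugose vector fields \cite{Ve}. It comes with a curvature bound, so we can resolve a single fiber and cut off near its singular locus while keeping a uniform bound on the energy of sections.

The second ingredient deals with the degenerate fibers at infinity. We show that a section of bounded energy through a general point of a non-uniruled component stays close to that point over a small disc. The rest of the degenerate fiber can then be discarded. Here we use Fish's compactness theorem \cite{Fi} to produce rational curves, as McLean did in \cite{ML}.

Finally, if $V$ is simply connected, a holomorphic $n$-form on an $n$-dimensional fiber extends to a form $\Omega$ on the total space. The fiber integral of $c_1(K_{U/V})\wedge\Omega\wedge\overline\Omega$ has nonzero degree on a general curve. Using the sections, we prove that it vanishes on enough spheres to be zero, which is a contradiction.

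\section{Technicalities on pseudoholomorphic curves}

\subsection{Sections and energy}

A \emph{Hamiltonian family} consists of a submersion $M\to S$, not necessarily proper, a closed two-form $\varpi$ that is nondegenerate on the fibers, and a compatible almost complex structure on the vertical tangent bundle. The $\varpi$-orthogonal complement of the vertical bundle is called horizontal, and the restriction $R$ of $\varpi$ to it is the \emph{curvature}. All of this pulls back along smooth maps to $S$.

Suppose that $S$ is a K\"ahler manifold. Lifting its complex structure horizontally defines an almost complex structure $J$ on $M$ for which $M\to S$ is holomorphic. On each relatively compact open set, $J$ is tamed by $\varpi+c\,\omega_S$ for $c\gg0$.

A \emph{stable section} over a nodal rational curve $C\subset S$ is a genus zero stable map to $M$ whose projection is the cycle $C$. Its nonconstant components lying in fibers are its \emph{bubbles}. If $e(s)\ge0$ denotes the energy of the vertical part of $ds$, then
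\begin{equation}\label{eq:energy}
\int s^*\varpi=e(s)+\int s^*R.
\end{equation}

\subsection{Virtual classes}\label{sec:virtual}

We use genus zero virtual fundamental classes \cite{FO,HS,Hi}; see \cite{Mc00} for the case of sections. Let $\M$ be a space of genus zero stable maps in a given homology class, with marked points constrained by smooth maps from closed oriented manifolds. If $\M$ is compact, it has a virtual class in the dual of $H^d(\M,\Q)$, where $d$ is the expected dimension. It has the following properties.
\begin{enumerate}
\item[(V1)] It is the fundamental class if $\M$ is regular. It is invariant under deformations of $J$ and of the constraints for which the parametrized moduli space is compact. Imposing a further constraint amounts to capping with the dual class.
\item[(V2)] The virtual class of the universal curve is the pullback of that of $\M$. In particular, it is a product class on an open set of the form $\M\times(\text{disc})$.
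\item[(V3)] Its restriction to the preimage of a boundary point of $\overline\M_{0,4}$ is the sum, over all splittings of the class and the marked points, of the fiber products of the virtual classes of the two sides.
\end{enumerate}
These properties are usually stated for closed targets. The constructions and proofs involve only a neighborhood of the images of the curves in question. We use them for open targets, and each time we verify that the curves remain in a compact set.

\subsection{Limits in open varieties}

Let $\omega$ be the Fubini--Study form on $\P^m$, normalized so that lines have area one.

\begin{thm}[{\cite[Theorem A]{Fi}}]\label{thm:fish}
Let $L$ be a compact almost Hermitian manifold with boundary. Consider a sequence of compact holomorphic curves in $L$, possibly disconnected and without constant components, with boundary in $\partial L$ and with bounded area and genus. After removing the preimage of a suitable arbitrarily thin collar of $\partial L$, a subsequence converges in the sense of Gromov.
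\end{thm}

\begin{lem}\label{lem:limit}
Let $M\to S$ be a Hamiltonian family over a K\"ahler manifold. Let $F$ be a fiber that is finite \'etale over a smooth locally closed subvariety of $\P^m$, with the induced K\"ahler structure. Let $s_i:C_i\to M$ be holomorphic maps from open subsets of nodal rational curves, with bounded area and with $e(s_i)\le E$. Assume that:
\begin{enumerate}
\item for each compact $L\subset M$, the set $s_i^{-1}(L)$ is compact for $i\gg0$;
\item $s_i(C_i)$ contains a path $\Gamma_i$ from a point $p_i\to p\in F$ to the boundary of a fixed small ball around $p$, and the images of the $\Gamma_i$ in $S$ converge to a point.
\end{enumerate}
Then $p$ lies on an algebraic curve in $F$ of geometric genus zero and degree at most $E$.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:fish} to an exhaustion of $M$ and pass to a diagonal subsequence. The limit contains a nontrivial continuum in $F$ through $p$. A component that is not contained in $F$ meets $F$ in a discrete set. Hence some nonconstant component through $p$ lies in $F$.

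The components lying in $F$ form a closed analytic curve of area at most $E$. By Bishop's extension theorem \cite{Bi}, applied to its image in $\P^m$, this curve is algebraic. Let $\Gamma$ be the normalization of an irreducible component through $p$. Every relatively compact domain in $\Gamma$ is the image of a planar Riemann surface under a proper holomorphic map. Such a map multiplies the intersection form on $H^1_c$ by its degree. So this form vanishes, and $\Gamma$ has genus zero.
\end{proof}

\section{Hamiltonian connections and Whitney equisingular morphisms}

\subsection{The isotopy lemma}

Let $U\subset\P^m\times V$ be closed and Whitney equisingular over $V$, with dense stratum $U^\circ$. Let $g:B\to V$ be a smooth map from a Riemannian manifold with an orthonormal frame $(e_i)$. The pullbacks of the strata, together with the complement of $g^*U$, stratify $W=\P^m\times B$. The strata are submersive over $B$, and their fibers are complex submanifolds.

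Complex Whitney stratifications satisfy Verdier's condition (w) by \cite{Te}, and (w) is preserved by transverse pullback. Thus, for strata $S_0$ and $S$ of $W$, the following holds in coordinates near any point of $S_0$:
\begin{equation}\label{eq:w}
\operatorname{dist}(\xi,T_xS)\le C\,|x-y|\,|\xi|\qquad(x\in S,\ y\in S_0,\ \xi\in T_yS_0).
\end{equation}
By \eqref{eq:w} and the compactness of $\P^m$, there is a smooth function $\Lambda\ge1$ on $B$ with the following property. At every point of every stratum, each unit vector of $B$ lifts to a tangent vector of the stratum whose $\P^m$-component has length at most $\Lambda$. Fix any such $\Lambda$.

\begin{prop}\label{prop:connection}
Let $O$ be a neighborhood of $g^*(U\setminus U^\circ)$ in $W$. There is a $C^1$ one-form $\alpha$ on $W$, zero on vertical vectors, such that $\varpi=\omega+d\alpha$ has the following properties.
\begin{enumerate}
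\item The form $\alpha$ is smooth on each stratum and vanishes on $g^*U^\circ\setminus O$. The horizontal spaces of $\varpi$ are tangent to the strata.
\item Parallel transport exists along every smooth path and depends continuously on the initial point and the path. It preserves the strata, and on each it is smooth and symplectic.
\item On horizontal lifts of unit vectors, $|\varpi|\le C\Lambda^2$ for a constant $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $e=e_i$. For a $C^1$ function $H$ on $W$, let $X_H$ be its fiberwise Hamiltonian vector field, defined by $\omega(X_H,\cdot)=dH$ on vertical vectors. Put $\xi_H=e+X_H$. Call $\xi_H$ \emph{rugose} along a stratum $S_0$ if, near each point of $S_0$,
\[
|\xi_H(x)-\xi_H(y)|\le C|x-y|\qquad(x\in W,\ y\in S_0).
\]
Let $|\cdot|_\Lambda$ be the norm for the metric on $W$ in which lengths on $B$ are multiplied by $\Lambda$. Let $W_d$ be the union of the strata of $g^*U$ of real dimension at most $d$. By induction on $d$ we construct a $C^1$ function $H$ such that:
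\begin{itemize}
\item $H$ is smooth outside $W_d$, and $H$ and $dH$ are smooth along each stratum;
\item $\xi_H$ is tangent to the strata in $W_d$ and rugose along them;
\item $|dH|_\Lambda\le C_d\Lambda$ for a constant $C_d$.
\end{itemize}
We start with $H=0$.

Suppose that $H$ has been constructed for $d-1$, and put $S=W_d\setminus W_{d-1}$. At $x\in S$ there is a unique vertical vector $\nu(x)$, orthogonal to the fiber of $S$, such that $\xi_H-\nu\in T_xS$. It satisfies
\[
|\nu|\le|X_H|+\Lambda\le(C_{d-1}+1)\Lambda.
\]
Locally on $W$, the length $|\nu(x)|$ is bounded by a constant times $\operatorname{dist}(\xi_H(x),T_xS)$. Hence rugosity and \eqref{eq:w} give, near each point of a stratum $S_0\subset W_{d-1}$,
\begin{equation}\label{eq:nu}
|\nu(x)|\le C|x-y|\qquad(x\in S,\ y\in S_0).
\end{equation}

The fibers of $S$ are complex, so $\omega(\nu,\cdot)$ vanishes on their tangent spaces. The vertical covector $-\omega(\nu,\cdot)$ therefore extends uniquely to a conormal covector $\ell$ of $S$ in $W$, and $|\ell|_\Lambda\le2|\nu|$.

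Choose a tubular neighborhood $\pi$ of $S$ in $W\setminus W_{d-1}$ and a cutoff function $\psi$ equal to one near zero. On normal vectors $z$ put
\[
G(z)=\psi(|z|_\Lambda/\delta)\,\ell(z),
\]
where $\delta$ is a small positive function on $S$ with $|d\delta|_\Lambda\le1$. Then $G=0$ and $X_G=-\nu$ along $S$. Let $\epsilon=\frac12\min(1,\operatorname{dist}(\cdot,W_{d-1}))$. If $\delta$ is small enough, then on the support of $G$ we have
\[
|x-\pi x|\le\epsilon(\pi x),\qquad |G(x)|\le\epsilon(\pi x)^2,\qquad |dG(x)|_\Lambda\le c\,\bigl(|\nu(\pi x)|+\epsilon(\pi x)\bigr)
\]
for an absolute constant $c$. The first inequality gives $|\pi x-y|\le2|x-y|$ for $y\in W_{d-1}$. So \eqref{eq:nu} yields $|dG(x)|\le C|x-y|$ locally, for $y\in S_0$. It follows that $G$ extends by zero to a $C^1$ function on $W$, and that $H+G$ has the required properties.

Let $H_i$ be the final function obtained from $e_i$, and put $\alpha=\sum H_ie^i$, where $(e^i)$ is the dual frame. By taking the tubes thin we arrange that $|H_i\,de^i|\le1$, and that the corrections for the strata other than $g^*U^\circ$ are supported in $O$. The last correction vanishes on $g^*U^\circ$. The horizontal lift of $e_i$ is $\xi_i=e_i+X_{H_i}$, so (1) holds. Property (3) follows from
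\[
\varpi(\xi_i,\xi_j)=\omega(X_{H_i},X_{H_j})+dH_j(\xi_i)-dH_i(\xi_j)+\sum_kH_k\,de^k(e_i,e_j).
\]

Horizontal lifts of paths exist by Peano's theorem and the compactness of $\P^m$. Suppose that a lift $x(\tau)$ meets a stratum at time $\tau_0$. Let $y(\tau)$ be the lift inside that stratum through the same point. Rugosity gives $|\dot x-\dot y|\le C|x-y|$, so $x=y$ near $\tau_0$. Thus lifts are unique and stay in one stratum, and uniqueness implies continuous dependence. On a stratum, this is parallel transport for a smooth closed two-form, so it is smooth and symplectic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isotopy}]
Use parallel transport along the radii of $B$.
\end{proof}

\subsection{Growth near a degenerate fiber}

\begin{lem}\label{lem:growth}
Let $Y$ be a projective compactification of $V$. Let $g$ be a holomorphic map from a disc to $Y$ with $g(t)\in V$ for $t\ne0$. Near $t=0$, one may take $\Lambda=C|t|^{-\theta}$ with $\theta<1$.
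\end{lem}

\begin{proof}
For a point $x$ of a stratum, let $\lambda(x)$ be the least length of the $\P^m$-component of a tangent lift of a unit vector. This does not depend on the unit vector, because the strata are now complex manifolds. The function $\lambda$ is globally subanalytic. Hence $\sup_{|t|=\rho}\lambda$ is either zero for small $\rho$ or asymptotic to $c\rho^{-\theta}$ for some $c>0$ and $\theta\in\Q$.

Suppose that $\theta\ge1$. The curve selection lemma gives an analytic arc $x(\tau)$, lying in one stratum for $\tau>0$, along which $t\to0$ and $\lambda\ge c'/|t|$. Then $|\dot x|\ge c'|\dot t|/|t|\to\infty$, which is impossible for an analytic arc.
\end{proof}

\section{Construction of pseudoholomorphic sections}\label{sec:sections}

Let $f:U\to V$ be flat, projective and Whitney equisingular, with normal fibers of dimension $n$. We use the coarsest Whitney stratification \cite[Corollary 3.8]{Pa}. Its dense stratum $U^\circ$ is the smooth locus of $U$, and it meets each fiber in the smooth locus of that fiber.

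Let $Y$ be a smooth projective compactification of $V$, and let $\overline U\subset\P^m\times Y$ be a compactification of $U$. For an integer $E$, let $\R_E\subset U$ be the union of $\Sing U$ and all rational curves of degree at most $E$ in the fibers of $f$. This set is Zariski closed.

Fix a smooth map $g:\P^1\to Y$ that is holomorphic near $0$ and maps $B=\P^1\setminus\{0\}$ into $V$. Assume that $\overline U$ is flat over $g(0)$. Let $P\to\P^1$ be the pullback of $\overline U$, normalized near the fiber over $0$, and assume that this fiber $P_0$ is reduced. Write $\R_{E,\rho}\subset P$ for the pullback of $\R_E$ to $\{|t|\ge\rho\}$.

Let $Z$ be a component of $P_0$. Let $Z^\circ\subset Z$ be a dense Zariski open set along which $P\to\P^1$ is smooth, and which is finite \'etale over a smooth locally closed subvariety of $\P^m$. Then
\[
P^\circ=(g|_B)^*U^\circ\cup Z^\circ
\]
is a manifold, open in $P$ and submersive over $\P^1$.

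Apply Proposition \ref{prop:connection} to $B$ with the round metric, choosing $O$ to avoid a neighborhood of $Z^\circ$ in $P^\circ$. Then $\varpi=\omega$ near $Z^\circ$, so $P^\circ$ is a Hamiltonian family over all of $\P^1$. By Lemma \ref{lem:growth},
\begin{equation}\label{eq:curv}
E_0:=\int_{B}\sup_{P_t^\circ}|R|<\infty.
\end{equation}
Fix an integer $E\ge2E_0$. Radial parallel transport from $\infty$ identifies $P|_B$ with $X\times B$, where $X=P_\infty$. Let $\varphi$ be the generator of $H^2_c(B)$. The aim of this section is the following statement.

\begin{prop}\label{prop:vanishing}
Let $u\in H^2(P)$, $a\in H^n(P)$ and $b\in H^n(X)$ satisfy
\[
u|_{P^\circ}=c_1(K_{P^\circ/\P^1}),\qquad a|_{\R_{E,\rho}}=0\ \text{ for all }\rho>0,\qquad u\cup a=b\times\varphi.
\]
If $Z$ is not uniruled, there is a dense Zariski open set $Z^*\subset Z^\circ$ such that $b$ vanishes on every $n$-cycle of $Z^*$, pushed into a nearby fiber.
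\end{prop}

Choose $Z^*$ so that it has trivial canonical bundle and meets no rational curve of degree at most $E$ in $Z$. By Thom's realization theorem, it suffices to consider a smooth map $\Sigma\to Z^*$ from a closed connected oriented $n$-manifold.

Fix a complete metric on $Z^*$, and let $\delta>0$ be much smaller than its injectivity radius near the image of $\Sigma$. Let $G$ be the closed $2\delta$-neighborhood of this image, and let $T_0$ be its open $4\delta$-neighborhood. Choose a product neighborhood $T=T_0\times\{|t|<\rho_1\}$ that is relatively compact in $P^\circ$ and compatible with the projection to $\P^1$.

\subsection{Resolving one fiber}

Let $X^\circ$ be the smooth locus of $X$, and let $(\tau,\vartheta)$ be polar coordinates on $B$ centered at $\infty$. On $X^\circ\times B$ the field $\partial_\tau$ is horizontal. The Poincar\'e homotopy formula therefore gives
\[
\varpi=\omega|_{X^\circ}+d\gamma,\qquad\gamma=H\,d\vartheta,\qquad R=\partial_\tau H\,d\tau\wedge d\vartheta,
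\]
for a smooth one-form $\gamma$.

Let $\widetilde X\to X$ be a resolution obtained by blowing up over $\Sing X$, and let $K\subset X^\circ$ be compact. Some exceptional divisor is relatively ample. Adding a small multiple of a suitable curvature form to $\omega$, we obtain a K\"ahler form $\widetilde\omega$ on $\widetilde X$ equal to $\omega$ near $K$. Choose $\chi:X^\circ\to[0,1]$ with compact support and equal to one near $K$. Equip $\widetilde X\times B$ with
\[
\varpi=\widetilde\omega+d(\chi\gamma),
\]
and with a compatible vertical almost complex structure that agrees with that of $P^\circ$ near $K\times B$. The curvature is $\chi R$. Thus the bound \eqref{eq:curv} holds independently of $K$.

Let $\rho<\rho_1$ be small and put $r=\rho/3$. For $K$ large, the part of $T$ over $|t|>r$ lies in $K\times B$, and we can glue to form a Hamiltonian family
\[
N=\bigl(\widetilde X\times\{|t|>r\}\bigr)\cup T\longrightarrow\P^1.
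\]
It has a continuous map $q:N\to P$. Its fibers over $|t|\le r$ are not compact.

We also need a doubled version of $N$. Blow up $\P^1\times\P^1$, with coordinates $(t,t')$, at $(0,\infty)$ and $(\infty,0)$. Let $S$ be the open set $|tt'|<1$, and put $S_\epsilon=\{tt'=\epsilon\}$. The curve $S_0$ is the union of two $(-1)$-curves $S_0^+=\{t'=0\}$ and $S_0^-=\{t=0\}$. Define a smooth map
\[
\beta:S\to\P^1,\qquad\beta(t,t')=t+\overline{t'}.
\]
For real $\epsilon\ge0$ we have $|\beta|=|t|+|t'|$ on $S_\epsilon$, and $\beta|_{S_\epsilon}$ is at most two-to-one. The family $\beta^*N$ restricts to $N$ over $S_0^+$. Over $S_{r^2}$, where $|\beta|\ge2r$, it restricts to the closed manifold $\widetilde X\times S_{r^2}$.

\subsection{Confinement of sections and bubbles}

\begin{lem}\label{lem:confine}
Let $\rho$ be sufficiently small, and let $O'$ be a neighborhood of $\R_{E,\rho}$ in $P$. For all sufficiently large $K$, the following hold.
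\begin{enumerate}
\item Let $s$ be a stable section of $\beta^*N$ over $S_0^\pm$, or over $S_\epsilon$ with $0\le\epsilon\le r^2$, such that $e(s)\le E$. Suppose that its image in $N$ contains a point $(p,t)\in G\times\{|t|\le\rho\}$. Then the part of $s$ over $\{|\beta|\le\rho\}$ maps into $T$, its $T_0$-coordinate stays within $\delta$ of $p$, and it has no bubbles.
\item Every nonconstant holomorphic sphere of area at most $E$ in a fiber of $N$ over $|t|\ge\rho$ is mapped by $q$ into $O'$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the absence of bubbles follows from the other assertions, since $\varpi$ is exact on a ball. If those assertions fail, there are $\rho_i\to0$, compact sets $K_i$ that we may take as large as we wish, and counterexamples $s_i$ with $p_i\to p\in G$.

Restrict $s_i$ to the open set on which $\beta^*N$ agrees with $\beta^*P^\circ$. If the $K_i$ grow fast enough, these restrictions satisfy condition (1) of Lemma \ref{lem:limit} in $M=\beta^*P^\circ$. Their areas are bounded, because their vertical energies and the areas of their projections are bounded. The part of $s_i$ over $\{|\beta|\le\rho_i\}$ is connected and leaves a fixed ball around $p$, while its projection shrinks to the node of $S_0$. So condition (2) holds with $F=Z^\circ$. The lemma gives a rational curve of degree at most $E$ through $p$, contrary to the choice of $Z^*$.

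If (2) fails, there are spheres, for an exhausting sequence $K_i$, whose images contain points converging to some $x\notin\R_{E,\rho}$ over $|t|\ge\rho$. In particular $x\in P^\circ$. None of these spheres fits in a small ball. Lemma \ref{lem:limit}, with $M=P^\circ$, gives a rational curve of degree at most $E$ through $x$ in its fiber. This is again a contradiction.
\end{proof}

Fix such a $\rho$. Since $a$ vanishes on the compact set $\R_{E,\rho}$, it vanishes on an open neighborhood $O''$. Choose a smaller open neighborhood $O'$ with closure in $O''$. Now fix $K$ as in Lemma \ref{lem:confine}, so large that its interior times $B$ contains the part of $P\setminus O'$ over $|t|\ge\rho$.

\subsection{A nonzero count}

Let $p$ be a point in the image of $\Sigma$. For a section class $A\in H_2(N,\mathbb Z)$, write $c(A)=-c_1(K_{N/\P^1})\cdot A$. Let $\M_A(p)$ be the space of stable sections in class $A$ through $(p,r)\in T$. It has expected real dimension $2c(A)$. If $\varpi(A)\le E_0$, these sections have $e\le E$ by \eqref{eq:energy}. They then remain in a compact subset of $N$ by Lemma \ref{lem:confine}, so $\M_A(p)$ is compact.

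\begin{lem}\label{lem:count}
There is a class $A$ with $\varpi(A)\le E_0$ and $c(A)=0$ for which the virtual count $n_A$ of $\M_A(p)$ is nonzero.
\end{lem}

\begin{proof}
For $0\le\epsilon\le r^2$, consider the stable sections of $\beta^*N$ over $S_\epsilon$ that have $\int s^*\varpi=0$, have vertical Chern number zero, and pass through the point with $T_0$-coordinate $p$ over $(r,\epsilon/r)$. By \eqref{eq:energy} and \eqref{eq:curv}, they satisfy $e\le2E_0$. By Lemma \ref{lem:confine} they remain in a compact set. Hence their virtual count is independent of $\epsilon$, by (V1).

For $\epsilon=r^2$ the target is the closed manifold $\widetilde X\times S_{r^2}$, and we may deform its structure to the product structure. The only curve is then the constant section through the given point, and it is regular. So the count is one.

The cross-ratio of the four points $t=\infty$, $t=1$, $t'=1$, $t'=\infty$ on $S_\epsilon$ is $\epsilon$. Thus (V3) computes the count for $\epsilon=0$. The normal bundles of $S_0^\pm$ have degree $-1$ and contribute neither deformations nor obstructions. We obtain
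\[
1=\sum_{A,A'}\mathrm{ev}_{0*}[\M_A(p)]\cdot\mathrm{ev}_{0*}[\M^-_{A'}],
\]
where $\M^-_{A'}$ is a space of stable sections over $S_0^-$, and $\mathrm{ev}_0$ is evaluation over the node.

In each nonempty term, $\varpi(A)$ and $\varpi(A')$ are at least $-E_0$ and sum to zero. So both are at most $E_0$, and Lemma \ref{lem:confine} applies to both sides. It shows that the first factor is a class in $H_{2c(A)}$ of the open $2\delta$-ball around $p$. It also shows that the second evaluation map is proper over this ball, where the intersection is taken. The ball is contractible, so a nonzero term has $c(A)=0$ and $n_A\ne0$.
\end{proof}

\subsection{The cycle swept out by sections}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
Take $A$ as in Lemma \ref{lem:count}. Let $\M$ be the space of stable sections in class $A$ whose value over $t=r$ is constrained to $\Sigma$. It is compact, of expected dimension $n$. By (V1), its virtual class pushes forward to $n_A[\Sigma]$.

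Let $\mathcal C\to\M$ be the universal curve, with evaluation map $\mathrm{ev}:\mathcal C\to N$, and put $h=q\circ\mathrm{ev}$. Over a small disc around $t=r$ there are no bubbles, so $\mathcal C$ is a product there. Representing $\varphi$ with support in this disc, we obtain from (V2)
\begin{equation}\label{eq:sweep}
\langle h^*(u\cup a),[\mathcal C]\rangle=\pm\,n_A\,\langle b,\Sigma\times\{r\}\rangle.
\end{equation}
We show that $h^*(u\cup a)=0$. Cover $\mathcal C$ by the open sets
\[
\mathcal C_1=h^{-1}(P\setminus\overline{O'}),\qquad\mathcal C_2=h^{-1}(O'').
\]
The class $h^*a$ vanishes on $\mathcal C_2$, so it suffices to prove that $h^*u$ vanishes on $\mathcal C_1$.

By Lemma \ref{lem:confine}, $\mathcal C_1$ meets no bubble. By the choice of $K$, it maps into the region where $N$ agrees with $P^\circ$. Hence $h^*u=c_1(\mathrm{ev}^*L)$ on $\mathcal C_1$, where $L=K_{N/\P^1}$.

Choose a unitary connection on $L$. For $s\in\M$, pull its Chern form back to the domain of $s$ and push it forward to a signed measure $\lambda_s$ on $\P^1$. This measure is the sum of a smooth form and of integer masses at the points where bubbles are attached. Its total mass is $-c(A)=0$, so Green's operator gives a solution of $d*d\psi_s=\lambda_s$.

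Away from the attaching points, add $\pm2\pi i*d\psi_s$ to the connection on the main component of $s$, choosing the sign that cancels the curvature. The resulting flat connection has trivial holonomy, because the masses are integers. Under Gromov convergence, the measures $\lambda_s$ converge weakly, and smoothly away from the attaching points of the limit. Thus parallel transport from $t=r$ depends continuously on the point of $\mathcal C_1$. It identifies $\mathrm{ev}^*L|_{\mathcal C_1}$ with the pullback of $L|_{\Sigma\times\{r\}}$. The latter bundle is trivial by the choice of $Z^*$.

The left side of \eqref{eq:sweep} is therefore zero. Since $n_A\ne0$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $f$ satisfy the hypotheses of Theorem \ref{thm:main}, and suppose that $f$ is not birationally isotrivial and that $\pi_1(V)$ is finite. Passing to the universal cover, we may assume that $V$ is simply connected. Let $Y$ be a smooth projective compactification with boundary divisor $D$. The variety $U$ has canonical singularities, by \cite{Ka99} and induction on $\dim V$.

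We write $I^{p,q}$ for Deligne's splitting of a mixed Hodge structure. It is compatible with pullback and cup product. For a projective algebraic set $F$ we use two facts from \cite{De}. First, $I^{p,q}H^*(F)=0$ if $q>\dim F$. Second, the kernel of pullback from $H^n(F)$ to a resolution is the part of weight less than $n$.

\begin{lem}\label{lem:model}
There are a projective compactification $\bar f:\overline U\to Y$ of $f$, a resolution $\widehat U\to\overline U$ that is an isomorphism over $U^\circ$, and a holomorphic $n$-form $\Omega$ on $\widehat U$ with the following properties.
\begin{enumerate}
\item The restriction of $\Omega$ to $U_v^\circ$ is nonzero for every $v\in V$.
\item Let $\D\subset\overline U$ be the closure of the zero divisor of $\Omega$, viewed as a section of $K_{U^\circ/V}$. Then $\D$ is $\Q$-Cartier, and all its components dominate $Y$.
\item The class of $\overline\Omega$ is the pullback of some $\eta\in I^{0,n}H^n(\overline U)$.
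\end{enumerate}
\end{lem}

\begin{proof}
Start with any compactification and any such resolution. Over the open subset of $V$ where $\widehat U$ is smooth, consider the map of local systems
\[
H^n(\widehat U_v,\Q)\to H^n(U_v^\circ,\Q).
\]
Its target is constant, because $U^\circ\to V$ is a fiber bundle and $V$ is simply connected. Its kernel consists of classes supported on a proper subvariety, so it is a sub-Hodge structure with no $(n,0)$-part. The orthogonal complement of the kernel for a polarization is therefore constant and contains $H^{n,0}(\widehat U_v)\ne0$.

By the global invariant cycle theorem \cite{De}, a nonzero $n$-form on $\widehat U_v$ extends to a holomorphic form $\Omega$ on $\widehat U$. Its class in $H^n(U_v^\circ)$ is nonzero for one $v$, hence for all $v$. This proves (1). Since the fibers of $f$ are irreducible, every component of $\D$ dominates $Y$.

Replace $\overline U$ by the relative canonical model of a resolution, and then by $\operatorname{Proj}\bigoplus_k\O(k\D)$. Both exist by \cite{BCHM}, and the second modification is small. Neither changes $U$, which is canonical and on which $\D\sim K_{U/V}$ is $\Q$-Cartier. Holomorphic forms are birational invariants, so (1) is preserved, and (2) now holds.

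Finally, $\overline U$ has canonical, hence rational, singularities. The map
\[
H^n(\overline U)\to H^n(\overline U,\O)=H^n(\widehat U,\O)
\]
is therefore surjective \cite{Ko}. Functoriality of the splitting gives (3).
\end{proof}

Embed $\overline U$ in $\P^m\times Y$ and put $u=c_1(\D)$. Let $Y'\supset V$ be the open set over which $\bar f$ is flat and the fibers of $\D$ have dimension less than $n$. Its complement has codimension at least two. Integration along the fibers, which commutes with base change, defines
\[
\kappa=\bar f_*(u\cup\bar\eta\cup\eta)\in H^2(Y').
\]

\begin{lem}\label{lem:positive}
The class $\kappa$ is nonzero.
\end{lem}

\begin{proof}
Over a very general complete intersection curve $C\subset Y'$, the family is not birationally isotrivial. Choose a finite cover $C'\to C$ and a semistable model $\pi:\mathcal Y\to C'$ mapping to $\widehat U$. By Kawamata's theorem for fibers with good minimal models \cite[Theorem 1.1]{Ka85}, the bundle $\pi_*\omega_{\mathcal Y/C'}^{\otimes k}$ has positive degree for some $k$. It thus has an ample subbundle. Taking a high symmetric power, we find $l>0$ such that $lK_{\mathcal Y/C'}-F$ is effective, where $F$ is a general fiber.

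Put $\Theta=i^{n^2}\Omega\wedge\overline\Omega$. Its integral over a prime divisor $W\subset\mathcal Y$ is nonnegative, and is positive exactly when $\Omega|_W\ne0$. Hence
\[
K_{\mathcal Y/C'}\cdot\Theta\ge\tfrac1l\,F\cdot\Theta>0.
\]

Represent $K_{\mathcal Y/C'}$ by the divisor of $\Omega$, and let $W$ be a prime divisor with $\Omega|_W\ne0$. If $W$ is vertical, it does not occur in this divisor, because the fibers are reduced. Suppose that $W$ is horizontal. Its image in $\overline U$ has dimension $n$, since $\eta$ is nonzero on it. Over $C$ the singular locus has dimension at most $n-1$. So $\mathcal Y$ agrees with the base change of $U^\circ$ at the generic point of $W$, and $W$ has the same multiplicity in the divisor of $\Omega$ as in the pullback of $\D$. That pullback is effective, so
\[
\int_{\mathcal Y}u\cup\Theta\ge K_{\mathcal Y/C'}\cdot\Theta>0.\qedhere
\]
\end{proof}

For each integer $E$, choose an algebraic stratification of $V$, with connected strata, for which $\mathcal K_E=Rf_*\C_{\R_E}$ is constructible. We call $g:\P^1\to Y'$ \emph{admissible} if it satisfies the assumptions of Section \ref{sec:sections} and $g|_B$ is transverse to all these stratifications.

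\begin{lem}\label{lem:span}
Admissible spheres span $H_2(Y',\Q)$.
\end{lem}

\begin{proof}
There is an exact sequence
\[
H_2(V,\Q)\to H_2(Y',\Q)\to\bigoplus_i\Q,
\]
where the last map records intersection numbers with the components $D_i$ of $D$. By the Hurewicz theorem, $H_2(V,\Q)$ is spanned by spheres.

A very general complete intersection curve $C\subset Y'$ is transverse to $D$ and to all the stratifications. Any sphere in $V$ can be deformed to parametrize a disc in $C$ near $0$. For each $i$, take a small disc in $C$ centered on $D_i$, and precompose it with $t\mapsto t^k$. For $k$ sufficiently divisible, the normalized central fiber is reduced. The boundary circle bounds a disc in $V$, and together the two discs form a sphere that meets $D$ only in one point of $D_i$, with multiplicity $k$.

These spheres span $H_2(Y',\Q)$. A generic perturbation away from $0$ makes them admissible.
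\end{proof}

\begin{lem}\label{lem:uniruled}
If $g$ is admissible, the pullback of $\eta$ to $\R_{E,\rho}$ vanishes for all $E$ and all $\rho>0$.
\end{lem}

\begin{proof}
Let $C\subset V$ be the restriction of a general complete intersection curve. Each component of $\R_E|_C$ either has dimension less than $n$ or is uniruled of dimension $n$. Indeed, $\Sing U$ has codimension at least two in the fibers, and the general fiber is not uniruled. Thus $H^{0,n}$ vanishes on a resolution of the closure of $\R_E|_C$. Since $\eta\in I^{0,n}$, it vanishes on that closure. In other words, the class $\eta\in\mathbb H^n(V,\mathcal K_E)$ restricts to zero on $C$.

We must show that it also vanishes after pullback to the disc $\Delta=\{|t|\ge\rho\}$. Let $V_0$ be the open stratum. Decreasing $\rho$, we may assume that $g(\partial\Delta)\subset V_0$. The disc meets $V\setminus V_0$ in finitely many points, transversely and in strata of codimension one. It retracts, compatibly with the strata, onto the union $\Delta'$ of small discs around these points and arcs joining them to a base point.

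The curve $C$ meets every stratum of codimension one transversely, and $\pi_1(C\cap V_0)\to\pi_1(V_0)$ is surjective by the Lefschetz theorem \cite{GM}. Slide each small disc along its stratum until it lies in $C$, dragging the arcs inside $V_0$. Then move the base point and the arcs into $C\cap V_0$. During this homotopy each point of $\Delta'$ stays in one stratum. The cohomology sheaves of the pullback of $\mathcal K_E$ are therefore constant along the homotopy. The pullback of $\eta$ vanishes at its end, hence also at its beginning. Proper base change completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove that $\kappa$ vanishes on every admissible sphere $g$. This contradicts Lemmas \ref{lem:positive} and \ref{lem:span}.

Form $P$ as in Section \ref{sec:sections}, and pull $u$ and $\eta$ back to it. The restriction of $u\cup\eta$ to $P_0$ lies in $I^{1,n+1}$, which is zero. So $u\cup\eta$ comes from $H_c^{n+2}(X\times B)$. That is, $u\cup\eta=b\times\varphi$ for some $b\in H^n(X)$, and
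\[
\langle\kappa,g\rangle=\pm\int_Xb\cup\bar\eta.
\]
The identifications $H^n(P_t)=H^n(X)$ for $t\in B$ do not depend on the trivialization.

Let $\X$ be a projective resolution of $P$ over a small disc around $0$. Choose it to map to $\widehat U$ and to have simple normal crossing central fiber $\sum m_j\widehat Z_j$. The pullback of $b$ to a nearby fiber is invariant under monodromy. By the local invariant cycle theorem \cite{Cl}, it is the restriction of some $b_0\in H^n(\X)$. Therefore
\begin{equation}\label{eq:sum}
\int_Xb\cup\bar\eta=\sum_jm_j\int_{\widehat Z_j}b_0\cup\Omega.
\end{equation}

Consider a component with $\Omega|_{\widehat Z_j}\ne0$. It is not uniruled. Its image in $\overline U$ has dimension $n$, since $\eta$ is nonzero on it. Hence it is birational to a component $Z$ of $P_0$. Choose $Z^\circ\subset Z$ as in Section \ref{sec:sections}, and shrink it so that $\X\to P$ is an isomorphism near it and $\Omega$ has no zero on it. Since $g(0)\in Y'$, we may also assume that its image misses $\D$. Then $\Omega$ identifies the pullback of $\O(\D)$ with $K_{P^\circ/\P^1}$ on all of $P^\circ$.

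By Lemma \ref{lem:uniruled}, Proposition \ref{prop:vanishing} applies with $a=\eta$. It shows that $b_0$ vanishes on a dense Zariski open subset of $\widehat Z_j$. Thus $b_0|_{\widehat Z_j}$ is supported on a divisor and has no component of type $(0,n)$. Its product with $\Omega$ is zero. Every term in \eqref{eq:sum} vanishes, so $\langle\kappa,g\rangle=0$.
\end{proof}

\section{Application to families with isolated hypersurface singularities}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Constancy of the multiset of Milnor sequences is equivalent to Whitney equisingularity. This is the criterion of Teissier and Brian\c con--Speder, in the global form of \cite[Theorem 6.2]{Pa}. Rational hypersurface singularities are Gorenstein and canonical, and varieties of general type have good minimal models. So Theorem \ref{thm:main} applies.
\end{proof}

Two canonically polarized varieties with canonical singularities are birational only if they are isomorphic. Hence a family in $\M_{n,v}^{\{\mu_s^{(*)}\}}$ with $p_g>0$, over a smooth quasi-projective base with finite fundamental group, has constant moduli map. This is the statement about strata made in the introduction.

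We end with two classes of bases to which Theorem \ref{thm:main} applies although they may be of log general type.

\begin{ex}[Complete intersections]
A smooth complete intersection $V\subset\P^N$ of dimension at least two is simply connected. Consider a flat projective family over $V$ of threefolds of general type with $p_g>0$ and isolated compound Du Val singularities. If the multiset of Milnor sequences is constant, the family is birationally isotrivial. This holds even when $\Omega_V$ is ample, in which case $V$ carries Viehweg--Zuo sheaves.
\end{ex}

\begin{ex}[Complements of nodal curves]
The complement of an irreducible nodal curve in $\P^2$ has finite cyclic fundamental group, by the theorem of Fulton and Deligne. Every family over it that satisfies the assumptions on $f$ and its general fiber in Theorem \ref{thm:main} is therefore birationally isotrivial, whatever the degree of the curve and the number of nodes.
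\end{ex}

\end{document}
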